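# Computing the Shannon capacity of a graph is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that computing the Shannon capacity $\Theta(G)$ of a finite simple graph is NP-hard. The problem remains NP-hard for $n$-vertex graphs if an additive error of $n^{1-\varepsilon}$ is allowed. The reduction is deterministic and the proof is self-contained.

## 1. Introduction

The Shannon capacity of a graph $G$ is
$$\Theta(G)=\lim_{g\to\infty}\alpha(G^{\boxtimes g})^{1/g},$$
where $\alpha$ is the independence number and $\boxtimes$ is the strong product [16]. How to compute it has been a central question of zero-error information theory since 1956.

Polak's thesis [15, Chapter 9] approaches the question for circular graphs, through semidefinite upper bounds and explicit independent sets. That programme has been continued in [11, 12], in part using Zuiddam's duality theorem [17]. We show that, unless P = NP, no polynomial-time method determines $\Theta$ in general.

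**Previous results.** Computing $\alpha$ is NP-hard, but the Lovász bound $\vartheta\ge\Theta\ge\alpha$ [14] can be approximated to any precision in polynomial time. Alon and Lubetzky [1] proved that no fixed number of terms of the sequence $\alpha(G^{\boxtimes g})^{1/g}$ approximates $\Theta(G)$ within a subpolynomial factor. They pointed out that the problem "is not even known to be NP-hard".

Hardness is known for some capacities of quantum channels [4, 5]. Uncomputability is known for channels specified by computable real transition probabilities [8]. These results do not apply when the input is a graph. To my knowledge, no standard complexity assumption was known to exclude a polynomial-time algorithm for $\Theta$.

**Theorem 1.** *There is a polynomial-time algorithm that, given a 3-CNF formula $\varphi$, outputs a graph $G$ and an independent set $S$ of $G$ such that:*

- *if $\varphi$ is unsatisfiable, then $\Theta(G)=|S|$;*
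- *if $\varphi$ is satisfiable, then $\Theta(G)\ge |S|+1$.*

Thus it is NP-hard even to decide whether block coding can improve on a given one-letter zero-error code.

**Corollary.** *For every fixed $\varepsilon>0$, it is NP-hard to approximate the Shannon capacity of an $n$-vertex graph within an additive error $n^{1-\varepsilon}$, or within a factor $1+n^{-\varepsilon}$.*

*Proof.* Let $G$ have $n_0$ vertices, and take $s=(3n_0)^{\lceil1/\varepsilon\rceil}$ disjoint copies. This multiplies $\Theta$ by $s$, and $n=sn_0$ satisfies $n^{1-\varepsilon}\le s/3$. The multiplicative statement follows because $\Theta\le n$. ∎

We do not settle whether $\Theta$ is computable, or whether approximation within a constant factor is hard.

**Outline.** The reduction must bound the independence numbers of all powers of $G$ whenever $\varphi$ is unsatisfiable. Unless P = NP, an efficiently computable bound such as $\vartheta$ cannot do this. We use a rank bound certified by matrices far too large to write down.

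Section 3 obtains such certificates for a *directed* problem. Sections 4 and 5 remove the direction. They construct graphs whose high powers supply the missing reverse relations at an inverse-polynomial loss. Section 6 combines the two constructions.

## 2. Notation and the rank bound

In a graph, write $u\perp v$ if $u$ and $v$ are distinct and non-adjacent. We define graphs by specifying this relation. Two tuples in a strong product satisfy $\perp$ exactly when some pair of corresponding coordinates does. For sets, $X\perp Y$ means $u\perp v$ for all $u\in X$ and $v\in Y$. A map $G\to G'$ that preserves $\perp$ gives $\Theta(G)\le\Theta(G')$.

Idempotent matrices are not assumed symmetric. For idempotents, $e\perp f$ means $ef=fe=0$, and we call them *orthogonal*. We will use that
$$ee'=0\ \text{ and }\ f'f=0\quad\Longrightarrow\quad e\otimes f\perp e'\otimes f'. \tag{1}$$

The next lemma is the fractional version of Haemers' bound [13], due to Blasiak [7]; see also Bukh and Cox [9].

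**Lemma 2.** *Let $V\neq0$ be a finite-dimensional vector space. Suppose each vertex $v$ of $G$ has an idempotent $E_v$ on $V$ of rank $(\dim V)/\kappa$, and $u\perp v$ implies $E_u\perp E_v$. Then $\Theta(G)\le\kappa$.*

*Proof.* The words of an independent set in $G^{\boxtimes g}$ give pairwise orthogonal idempotents on $V^{\otimes g}$, each of rank $(\dim V)^g/\kappa^g$. There are at most $\kappa^g$ of them. ∎

## 3. A directed problem

**Proposition 3.** *Fix a constant $H_0\ge2$. From $\varphi$ one can compute in polynomial time a power of two $H\ge H_0$, a set $D$ with an irreflexive relation $\to$, and a subset $D_0$ of size $H-1$ whose distinct elements are related in both directions, such that:*

*(a) If $\varphi$ is satisfiable, there are $p_0,\dots,p_{H-1}\in D$ with $p_i\to p_j$ for all $i<j$.*

*(b) If $\varphi$ is unsatisfiable, there are idempotents $E_p$ ($p\in D$) on a finite-dimensional rational space $V\ne0$, each of rank $(\dim V)/(H-1)$, with $E_pE_{p'}=0$ whenever $p\to p'$.*

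This compares the acyclic-subgraph bound and the rank bound familiar from index coding [3]. The proof uses Barrington's commutator trick [2]. It encodes group relations by linear dependencies, as in Dowling geometries (compare [10]).

*Proof.* **Step 1: permutations.** Let $\varphi$ have $n$ variables and $c\ge1$ clauses. For $y\in\mathbb F_2^n$, let $\tau_j(y)$ be the transposition $(j-1\ \ j)$ if $y$ satisfies clause $j$, and the identity otherwise. The product $\Pi=\tau_c\cdots\tau_1$ sends $0$ to $c$ exactly when $y$ satisfies $\varphi$. Hence the permutation
$$W(y)=\big(\Pi^{-1}\,(c\ \ c+1)\,\Pi\,(0\ \ c+2)\big)^2$$
of $\{0,\dots,c+2\}$ is a 3-cycle if $y$ satisfies $\varphi$, and the identity otherwise. Write $W(y)=\pi_\ell(y)\cdots\pi_1(y)$, where $\ell=4c+4$ and each factor depends on at most three variables. We read the index $j$ of $\pi_j$ modulo $\ell$.

Let $\Omega=\mathbb F_2^n\times\{0,\dots,c+2\}$, and let $\epsilon_i$ be the $i$th unit vector. For $\xi\in\mathbb F_2^n$, define permutations of $\Omega$ by
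$$P_{j,\xi}(y,s)=(y,\ \pi_j(y+\xi)s),\qquad T_i(y,s)=(y+\epsilon_i,\ s).$$
We identify $(j,\xi)$ and $(j,\xi')$ when $\xi$ and $\xi'$ agree on the variables read by $\pi_j$. This leaves at most $8\ell$ pairs.

Let $Z$ be the rational vector space whose basis is the set of bijections $\beta:\Omega\to\{1,\dots,|\Omega|\}$. A permutation $g$ of $\Omega$ acts on $Z$ by $\beta\mapsto\beta\circ g^{-1}$. Let $M_s$ multiply the basis vector $\beta$ by the number $\beta(0,s)$. Then
$$T_iP_{j,\xi}=P_{j,\xi+\epsilon_i}T_i,\qquad P_{j,\xi}M_s=M_{\pi_j(\xi)s}P_{j,\xi}, \tag{2}$$
and $M_s-M_{s'}$ is invertible for $s\ne s'$.

**Step 2: forms and rules.** Take $\nu=2(n+1)\ell$ unknowns $\psi^\sigma_{i,j}\in Z$, where $\sigma\in\{1,2\}$, $0\le i\le n$ and $j\in\mathbb Z_\ell$. Our *forms* are these unknowns and the following *edge forms*:
$$\begin{aligned}
h^\sigma_{i,j,\xi}&=\psi^\sigma_{i,j}-P_{j,\xi}\,\psi^\sigma_{i,j-1},\\
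v^\sigma_{i,j,b}&=\psi^\sigma_{i,j}-T_i^{\,b}\,\psi^\sigma_{i-1,j}\qquad(i\ge1,\ b\in\{0,1\}),\\
w_{j,s}&=\psi^2_{n,j}-M_s\,\psi^1_{n,j}.
\end{aligned}$$
The two unknowns in an edge form are its *ends*. We use the following rules, each with a set of premises and one conclusion.

1. An edge form and one of its ends imply the other end. The two ends imply the edge form.
2. $h^\sigma_{i-1,j,\xi},\ v^\sigma_{i,j-1,b},\ v^\sigma_{i,j,b}\ \Rightarrow\ h^\sigma_{i,j,\xi+b\epsilon_i}$.
3. $w_{j-1,s},\ h^1_{n,j,\xi},\ h^2_{n,j,\xi}\ \Rightarrow\ w_{j,\pi_j(\xi)s}$.
4. $w_{0,s},\ w_{0,s'}\ \Rightarrow\ \psi^1_{n,0}$, for $s\ne s'$.
5. $h^\sigma_{0,1,0},\dots,h^\sigma_{0,\ell-1,0}\ \Rightarrow\ h^\sigma_{0,\ell,0}$.

Add identically zero forms until the number of forms is $H-1$, for the least possible power of two $H\ge H_0$. Make each added form the conclusion of a rule without premises.

Call a rule *valid* if its conclusion vanishes whenever its premises do. Rules 1–4 are always valid, by (2) and the invertibility of $P_{j,\xi}$, $T_i$, $M_s$ and $M_s-M_{s'}$. If $\varphi$ is unsatisfiable, then $P_{\ell,0}\cdots P_{1,0}=1$, so rule 5 is valid too.

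**Step 3: the relation.** Let $D$ consist of all rule instances, $\nu$ further elements called *stars*, and a separate set $D_0$ of $H-1$ elements. Put $p\to p'$ in the following cases:

- both are rules, and the conclusion of $p'$ does not occur in $p$;
- $p$ is a rule and $p'$ is a star;
- they are distinct stars, or distinct elements of $D_0$.

Only the names of forms and rules are needed here, so this takes polynomial time.

**Proof of (a).** Let $y$ satisfy $\varphi$, and let $s$ be a point moved by $W(y)$. Start with the forms $h^\sigma_{0,j,0}$ for $1\le j<\ell$, all forms $v^\sigma_{i,j,y_i}$, and $w_{0,s}$. These $\nu-1$ edge forms make a spanning tree on the unknowns.

Rules 5 and 2 derive every $h^\sigma_{n,j,y}$. Rule 3, applied $\ell$ times, derives $w_{0,W(y)s}$. Rule 4 then derives $\psi^1_{n,0}$, and rule 1 derives all unknowns and edge forms.

Including the padding, we obtain a sequence of $(H-1)-(\nu-1)$ rules, each deriving a new form from known ones. Followed by the $\nu$ stars, this is the required sequence of length $H$.

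**Proof of (b).** Let $V=Z^{H-1}$, with one coordinate for each form. Let $\mathcal C\subseteq V$ be the space of value lists of the forms. The unknowns are among the forms, so $\dim\mathcal C=\nu\dim Z$.

Let $p$ be a rule with premise set $I$ and conclusion $f$; note that $f\notin I$. By validity, there is a linear map $\Phi:Z^I\to Z$ with $\zeta_f=\Phi(\zeta_I)$ for all $\zeta\in\mathcal C$. For $\zeta\in V$, let $E_p\zeta$ have $\zeta_f-\Phi(\zeta_I)$ in coordinate $f$ and zero elsewhere. Then $E_p$ is an idempotent whose image is coordinate $f$. It annihilates $\mathcal C$ and every coordinate not occurring in $p$.

For the stars, take $\nu$ pairwise orthogonal idempotents of rank $\dim Z$ with images in $\mathcal C$. For $D_0$, take the coordinate projections. All required products vanish. ∎

## 4. A gadget of constant size

Let $\mathbb L=\mathbb Q[t,t^{-1}]$. The aim of this section is the following finite object, which does not depend on $\varphi$.

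**Proposition 4.** *For some $d$ there is an alphabet $A$ of $4d+2$ letters, of which $4d-2$ are ordinary, two have type 0 and two have type 1. Each letter $i$ carries a rank-one idempotent $e_i\in M_4(\mathbb Q)$, a column $a_i\in\mathbb L^d$ and a row $b_i\in\mathbb L^d$ with $b_ia_i=1$, such that:*

*(a) if $i$ has type 0 and $j$ has type 1, then $e_je_i=0$;*

*(b) for every other unordered pair of distinct letters $i,j$, either $e_i\perp e_j$, or both $b_ia_j$ and $b_ja_i$ lie in $t\,\mathbb Q[t]$.*

### 4.1 The algebra of orthogonality relations

Let $\mathcal A$ be the unital associative $\mathbb L$-algebra with one generator $\hat e$ for each idempotent $e\in M_4(\mathbb Q)$, and with relations
$$\hat I=1,\qquad \hat e\hat f=0\ \text{ and }\ \widehat{e+f}=\hat e+\hat f\quad\text{whenever } e\perp f.$$
Each $\hat e$ is idempotent. Both $\hat e\mapsto e$ and $\hat e\mapsto e^{\mathsf T}$ define homomorphisms $\mathcal A\to M_4(\mathbb L)$. Therefore, for $\gamma\in\mathbb L$,
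$$\gamma\,\hat e\hat f=0\quad\Longrightarrow\quad \gamma=0\ \text{ or }\ e\perp f. \tag{3}$$

**Lemma 5.** *If $e$ and $f$ have rank two and $fe=0$, then $\hat e\hat f+\hat f\hat e=\hat e+\hat f-1$. Consequently $\hat e\hat f\hat e=\hat f\hat e\hat f=0$.*

*Proof.* Let $\mathcal N=\{K: eK=K,\ Ke=0\}$. For $K\in\mathcal N$ the matrix $e+K$ is idempotent. Put $\eta(K)=\widehat{e+K}-\hat e$.

A basis $u_1,u_2$ of $\operatorname{im}e$ splits $e=e_1+e_2$ into orthogonal idempotents with images $\mathbb Qu_1$ and $\mathbb Qu_2$. For all $K,K'\in\mathcal N$, the matrices $e_1+e_1K$ and $e_2+e_2K'$ are orthogonal idempotents. Additivity therefore gives
$$\eta(K)=\eta(e_1K)+\eta(e_2K). \tag{4}$$

Let $\phi$ be a row vector with $\phi e=0$. Applying (4) to the bases $u_1,u_2$ and $-u_1,u_1+u_2$ gives
$$\eta((u_1+u_2)\phi)=\eta(u_1\phi)+\eta(u_2\phi),\qquad \eta(u_2\phi)=\eta(-u_1\phi)+\eta((u_1+u_2)\phi).$$
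Thus $\eta(-u\phi)=-\eta(u\phi)$ for every nonzero $u\in\operatorname{im}e$. Each $e_iK$ has the form $u\phi$, so (4) yields $\eta(-K)=-\eta(K)$ for all $K\in\mathcal N$.

Hence $\hat e+\eta(K)$ and $\hat e-\eta(K)$ are both idempotent. Adding these two equations gives $\eta(K)^2=0$.

Now $\ker f=\operatorname{im}e$, so $K=I-f-e$ lies in $\mathcal N$. We obtain $(1-\hat f-\hat e)^2=0$, which is the first identity. Multiplying it by $\hat e$ or by $\hat f$ gives the other two. ∎

### 4.2 Turning identities into triangular systems

A *frame* is a set $F$ of nonzero, pairwise orthogonal idempotents in $M_4(\mathbb Q)$ with sum $I$. The $\mathbb L$-span of $\{\hat e:e\in F\}$ is a unital subalgebra $\mathcal A_F$. A vector *lies over $F$* if all its entries are in $\mathcal A_F$. Each defining relation of $\mathcal A$ involves only idempotents that are sums of members of a single frame.

**Lemma 6.** *Let $k=(k_0,\dots,k_4)^{\mathsf T}\in\mathcal A^5$ have $k_0=1$. Let $B_i\in\mathcal A^5$ be finitely many rows with $B_ik=0$, where $B_i$ lies over a frame $F_i$. Then there are integers $d\ge5$ and $g\ge0$, together with*

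- *rows $\tilde B_i\in\mathcal A^d$, lying over $F_i$ and beginning with $B_i$, and*
- *rows $R_j\in\mathcal A^d$ and columns $C_j\in\mathcal A^d$ for $1\le j\le d-4$, each pair $R_j,C_j$ lying over a common frame,*

*such that:*

*(i) $R_jC_j=1$, and $R_jC_l=0$ for $j<l$;*

*(ii) $R_j$ begins with five zeros for $j\le g$;*

*(iii) $\tilde B_iC_j=0$ for $j>g$.*

*Proof.* Let $\mathcal F$ be the free $\mathbb L$-algebra on the generators $\hat e$, and let $f\mapsto\bar f$ be the quotient map to $\mathcal A$. Take the free left $\mathcal A$-module on symbols $[w]$ and $[e,w]$, where $w$ ranges over words in the generators and $e$ over idempotents. Define $[f]$ for $f\in\mathcal F$ by $\mathbb L$-linearity.

Give every symbol $\sigma\ne[1]$ a *definition* $\Delta_\sigma$:
$$\Delta_{[e,w]}=[e,w]-[w],\qquad \Delta_{[\hat ew]}=[\hat ew]-\hat e\,[e,w].$$
The other symbol occurring in $\Delta_\sigma$ is the *predecessor* of $\sigma$. We have $[\hat ew]-\hat e[w]=\Delta_{[\hat ew]}+\hat e\,\Delta_{[e,w]}$. Induction on the length of a monomial therefore gives:

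> $(*)$ Suppose $P\in\mathcal F$ involves only idempotents that are sums of members of a frame $F$. Then, for every $f\in\mathcal F$, the element $[Pf]-\bar P[f]$ is an $\mathcal A_F$-linear combination of definitions.

Lift $k_l$ to $\kappa_l\in\mathcal F$, with $\kappa_0=1$. Lift the entries of $B_i$ to linear combinations $\beta_{il}$ of the generators from $F_i$. Each sum $\sum_l\beta_{il}\kappa_l$ lies in the ideal of relations. So these sums lie in the $\mathbb L$-span of a finite list $f_1,\dots,f_g$ in which each $f_j$ is either

- $Pw$, with $P$ a defining relation and $w$ a word, or
- $\hat ef_{j'}$, with $j'<j$.

By $(*)$ we obtain the following linear dependencies, each with coefficients lying over one frame.

- For each $j\le g$, the element $[f_j]$ is a combination of definitions and earlier elements $[f_{j'}]$.
- For each $i$, the element $\sum_lB_{il}[\kappa_l]$ is an $\mathcal A_{F_i}$-combination of definitions and the $[f_j]$.

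Let $\Sigma$ be a finite set of symbols that is closed under predecessors and contains all symbols used so far. Put $d=4+g+|\Sigma|$. Let $\Xi$ be the $d\times|\Sigma|$ coefficient matrix whose rows are
$$[\kappa_0],\dots,[\kappa_4],\qquad [f_1],\dots,[f_g],\qquad \Delta_\sigma\quad(\sigma\in\Sigma,\ \sigma\ne[1]).$$
Every column of $\Xi$ lies over a frame. Indeed, column $[w]$ has scalar entries, and column $[e,w]$ has entries in $\{0,1,-\hat e\}$.

The dependencies above give rows $R_1,\dots,R_g$ and $\tilde B_i$ that annihilate $\Xi$, where $R_j$ has coefficient $1$ at $[f_j]$. For $j\le g$, let $C_j$ be the unit column at $[f_j]$.

For the remaining $|\Sigma|$ pairs, list $\Sigma$ with predecessors first. Pair column $\sigma$ of $\Xi$ with the unit row at $\Delta_\sigma$; for $\sigma=[1]$, use the unit row at $[\kappa_0]=[1]$. The row of $\Xi$ so selected has coefficient $1$ at $\sigma$ and involves no later symbol. Properties (i)–(iii) follow. ∎

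### 4.3 Proof of Proposition 4

On $\mathbb Q^2\oplus\mathbb Q^2$ define rank-two idempotents
$$x(u,v)=(u,0),\qquad y(u,v)=(v,v),\qquad z(u,v)=(0,v-u).$$
They satisfy $yx=zy=xz=0$, so Lemma 5 applies to each pair. Put
$$k_0=1,\quad k_1=\hat x,\quad k_2=t\,\hat z\hat x,\quad k_3=t^{-2}\hat y\hat x-t^2\hat y\hat z\hat x,\quad k_4=t\,\hat zk_3.$$
Consider the following nine triples $(e,a,b)$, where $\delta_0,\dots,\delta_4$ are the unit columns.

| group | $e$ | $a$ | $b$ |
|---|---|---|---|
| I | $I-x$ | $\delta_1$ | $(0,1,0,0,0)$ |
| I | $I-z$ | $\delta_2$ | $(0,0,1,0,0)$ |
| I | $I-y$ | $\delta_3$ | $(0,0,0,1,0)$ |
| I | $I-z$ | $\delta_4$ | $(0,0,0,0,1)$ |
| II, triple $X$ | $x$ | $\delta_1$ | $(0,1,0,-t^{-2},t)$ |
| II | $z$ | $\delta_2$ | $(0,-t,1,0,0)$ |
| II, triple $Y$ | $y$ | $\delta_3$ | $(0,-t^{-2},t,1,0)$ |
| II | $z$ | $\delta_4$ | $(0,0,0,-t,1)$ |
| III | $x$ | $\delta_0$ | $(1,-1,0,0,0)$ |

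Each triple satisfies $ba=1$ and $\hat e\,bk=0$. The second equation is immediate except for $X$. There Lemma 5 gives
$$\begin{aligned}
\hat x\,bk&=\hat x-t^{-4}\hat x\hat y\hat x+\hat x(\hat y\hat z+\hat z\hat y)\hat x-t^4\hat x\hat z\hat y\hat z\hat x\\
&=\hat x+\hat x(\hat y+\hat z-1)\hat x=0.
\end{aligned}$$

Apply Lemma 6 to the nine rows $B=\hat eb$, with frames $\{e,I-e\}$. Extend each $a$ by zeros. Extend each $b$ to the row in $\mathbb L^d$ determined by $\hat e\tilde B=\hat eb$.

Each pair $(R_j,C_j)$, lying over a frame $F$, supplies a further group of triples. Write $R_j=\sum_{e\in F}\hat e\,b_e$ and $C_j=\sum_{e\in F}\hat e\,a_e$, and take the triples $(e,a_e,b_e)$. Since $R_jC_j=1$, we have $b_ea_e=1$.

Order the groups as follows: those with $j\le g$, then I, II and III, then those with $j>g$, with $j$ increasing throughout. If $(e,a,b)$ is in an earlier group than $(e',a',b')$, then
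$$e\perp e'\quad\text{or}\quad ba'=0. \tag{5}$$
Among I, II and III this is read off the table. Between a group with $j\le g$ and the table it follows from (ii). In the other cases, multiply the vanishing product in (i) or (iii) by $\hat e$ on the left and $\hat e'$ on the right, and use (3).

Now consider two distinct triples in the same group, other than the pair $\{X,Y\}$. Either their idempotents are orthogonal, or both cross products $ba'$ and $b'a$ lie in $t\,\mathbb Q[t]$.

In the $h$th group, multiply the columns by $t^{-Mh}$ and the rows by $t^{Mh}$. This preserves (5) and all products within a group. For large $M$, every product of a later row with an earlier column lies in $t\,\mathbb Q[t]$. So condition (b) holds for all pairs of triples except $\{X,Y\}$.

Finally, split each idempotent into pairwise orthogonal rank-one idempotents, each keeping the same $a$ and $b$. This gives $4(d-4)+9\cdot2=4d+2$ letters. Give the two pieces of $X$ type 0 and the two pieces of $Y$ type 1. Condition (b) persists, and (a) follows from $yx=0$. ∎

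## 5. Removing the direction

Suppose each element $u$ of a set $\Lambda$ has an integer label $\lambda(u)$ and a nonzero idempotent $e_u$. Make $\Lambda$ a graph by declaring $u\perp v$ when, possibly after exchanging $u$ and $v$,
$$e_u\perp e_v\qquad\text{or}\qquad \lambda(u)<\lambda(v)\ \text{ and }\ e_ve_u=0. \tag{6}$$
We regard an unlabelled set of nonzero idempotents as a graph through ordinary orthogonality.

**Proposition 7.** *There is an absolute constant $r$ with the following property. For $H=2^k\ge2$, one can construct in time polynomial in $H$*

- *a set $\Lambda$ with labels in $\{0,\dots,H-1\}$ and rank-one idempotents $e_u\in M_m(\mathbb Q)$, and*
- *a set $U$ of rank-one idempotents in $M_N(\mathbb Q)$ that contains the $N$ coordinate projections,*

*where $m\ge4$, such that*
$$\Theta(\Lambda\boxtimes U)\ \ge\ (1-H^{-2})^{r+2}\,HmN.$$

The proof trades a formal parameter for extra dimensions, an idea that goes back to Bini's treatment of border rank [6]. It then uses independent sets in powers of $\Lambda\boxtimes U$ to build independent sets in higher powers of the same graph.

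*Proof.* **Step 1: the graph $\Lambda$.** Take the alphabet $A$ of Proposition 4, and call the letters of type 0 or 1 *special*. Put
$$n=12dk,\qquad m=4^n,\qquad Q=d^n.$$
Let $\Lambda$ consist of the words $u\in A^n$ that have at least $k$ special letters, with every special letter after the $k$th of type 0. The types of the first $k$ special letters are the binary digits of $\lambda(u)$, most significant first. Put $e_u=\bigotimes_ie_{u_i}$.

Each label occurs equally often. The words of label $0$ are those that use only the $4d$ letters not of type 1 and contain at least $k$ special letters. Let $\chi$ count the special letters in a uniformly random word over these $4d$ letters. Then
$$\Pr[\chi<k]\le 2^k\,\mathbb E\,2^{-\chi}=2^k\Big(1-\frac1{4d}\Big)^n\le H^{-2}.$$
Consequently
$$|\Lambda|\ge(1-H^{-2})\,HmQ. \tag{7}$$

Choose an integer $c\ge2$ such that all exponents of $t$ in the vectors $a_i,b_i$ have absolute value at most $(c-1)/2$. Define
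$$a_u=\bigotimes_{i=1}^n a_{u_i}\big(t^{c^{n-i}}\big),\qquad b_u=\bigotimes_{i=1}^n b_{u_i}\big(t^{c^{n-i}}\big).$$
These vectors have length $Q$, and their exponents have absolute value less than $c^n/2$. We claim that
$$b_ua_u=1,\qquad b_ua_v\in t\,\mathbb Q[t]\quad\text{if $u$ and $v$ are adjacent in }\Lambda. \tag{8}$$

The first equation is clear. For the second, let $i$ be the first position at which the adjacent words $u$ and $v$ differ. If $u_i$ and $v_i$ had types 0 and 1 in some order, the labels would first differ at this letter. Proposition 4(a) and (6) would then give $u\perp v$. Likewise $e_{u_i}\perp e_{v_i}$ would give $u\perp v$.

So by Proposition 4(b), the $i$th factor of $b_ua_v$ has only exponents at least $c^{n-i}$. Earlier factors equal $1$. The product of the later factors has only exponents at least
$$-(c-1)\sum_{j>i}c^{n-j}=1-c^{n-i}.$$
This proves (8).

**Step 2: the graph $U$.** Since $c^n$ is a fixed power of $H$, we can fix $r$, independent of $k$, such that $(r+1)c^n\le H^{r-2}$. Put $L=H^r$ and $\Delta=\lfloor(r+1)c^n/2\rfloor$.

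Let $W$ be the rational space of columns in $\mathbb L^{Q^{r+1}}$ whose exponents lie in $[-\Delta,L+\Delta)$. Put $N=m^r\dim W$, so that
$$N\le(1+H^{-2})\,H^rm^rQ^{r+1}. \tag{9}$$

For $\mathbf v\in\Lambda^{r+1}$, let $a_{\mathbf v}=\bigotimes_i a_{v_i}$ and $b_{\mathbf v}=\bigotimes_i b_{v_i}$, using the same variable $t$ in every factor. For $0\le j<L$, define a rank-one idempotent on $W$ by
$$\rho_{\mathbf v,j}(w)=(\text{coefficient of }t^j\text{ in }b_{\mathbf v}w)\cdot t^ja_{\mathbf v}.$$
If $\mathbf v\not\perp\mathbf v'$ in $\Lambda^{\boxtimes(r+1)}$, then (8) shows that $b_{\mathbf v}a_{\mathbf v'}$ is a polynomial. Its constant term vanishes unless $\mathbf v=\mathbf v'$. Hence
$$\mathbf v\not\perp\mathbf v',\quad j\le j',\quad(\mathbf v,j)\ne(\mathbf v',j')\quad\Longrightarrow\quad\rho_{\mathbf v,j}\,\rho_{\mathbf v',j'}=0. \tag{10}$$

For $\mathbf u\in\Lambda^r$, put $e_{\mathbf u}=\bigotimes_ie_{u_i}$ and $\lambda(\mathbf u)=\sum_i\lambda(u_i)H^{r-i}$, which is less than $L$. Let $U$ consist of all matrices $\rho_{\mathbf v,\lambda(\mathbf u)}\otimes e_{\mathbf u}$ together with the $N$ coordinate projections.

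Since $n=O(\log H)$, all cardinalities, dimensions and bit lengths are polynomial in $H$. Both graphs can therefore be constructed in polynomial time.

**Step 3: independent sets.** For $\mathbf u\in\Lambda^r$, define
$$S_{\mathbf u}=\big\{(\mathbf v,\ \rho_{\mathbf v,\lambda(\mathbf u)}\otimes e_{\mathbf u}):\mathbf v\in\Lambda^{r+1}\big\}\subseteq\Lambda^{\boxtimes(r+1)}\boxtimes U.$$
By (10) with $j=j'$, this is an independent set of size $|\Lambda|^{r+1}$. Moreover,
$$u_i\perp u_i'\text{ at the first position $i$ where $\mathbf u,\mathbf u'$ differ}\quad\Longrightarrow\quad S_{\mathbf u}\perp S_{\mathbf u'}. \tag{11}$$

This is clear if $e_{u_i}\perp e_{u'_i}$. Otherwise, by (6), we may assume that $\lambda(\mathbf u)<\lambda(\mathbf u')$ and $e_{\mathbf u'}e_{\mathbf u}=0$. For any $\mathbf v,\mathbf v'$, either $\mathbf v\perp\mathbf v'$, or (10) gives $\rho_{\mathbf v,\lambda(\mathbf u)}\rho_{\mathbf v',\lambda(\mathbf u')}=0$. In the latter case the two $U$-coordinates are orthogonal by (1). This proves (11).

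**Step 4: the recursion.** Write $\alpha_g=\alpha((\Lambda\boxtimes U)^{\boxtimes g})$, and let $J$ be an independent set attaining this value. Write its elements as $(u,\omega)$, with $u\in\Lambda^g$ and $\omega\in U^g$.

To each tuple $((u^1,\omega^1),\dots,(u^r,\omega^r))\in J^r$ associate the set
$$\{(\omega^1,\dots,\omega^r)\}\times\prod_{j=1}^gS_{(u^1_j,\dots,u^r_j)}.$$
It is an independent set of size $|\Lambda|^{(r+1)g}$ in
$$U^{\boxtimes rg}\boxtimes\big(\Lambda^{\boxtimes(r+1)}\boxtimes U\big)^{\boxtimes g}\ \cong\ (\Lambda\boxtimes U)^{\boxtimes(r+1)g}.$$

Take two distinct tuples, and mark the entries of the second with a tilde. Let $i$ be the first index at which they differ. Since $J$ is independent, either $\omega^i\perp\tilde\omega^i$, or $u^i_j\perp\tilde u^i_j$ for some $j$. In both cases the two associated sets satisfy $\perp$, by (11) in the second case. Therefore
$$\alpha_{(r+1)g}\ \ge\ \alpha_g^{\,r}\,|\Lambda|^{(r+1)g}.$$

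Take $g$th roots and let $g\to\infty$. For $\theta=\Theta(\Lambda\boxtimes U)$ we obtain $\theta^{r+1}\ge\theta^r|\Lambda|^{r+1}$. By (7) and (9),
$$\theta\ \ge\ |\Lambda|^{r+1}\ \ge\ (1-H^{-2})^{r+2}\,HmN.\qquad∎$$

## 6. Proof of Theorem 1

Apply Proposition 3 with $H_0=2(r+2)$, and then Proposition 7 with the resulting $H$. Let $\mathcal E$ consist of the matrices $e_u$ ($u\in\Lambda$) and the $m$ coordinate projections of $\mathbb Q^m$. Define a graph $B$ on $D\times\mathcal E$ by
$$(p,e)\perp(p',e')\iff(p\to p'\ \text{ or }\ ee'=0)\ \text{ and }\ (p'\to p\ \text{ or }\ e'e=0).$$
This relation is symmetric and irreflexive.

Output $G=B\boxtimes U$. Let $S$ be the set of triples consisting of an element of $D_0$, a coordinate projection in $\mathcal E$ and a coordinate projection in $U$. Then $S$ is independent and $|S|=(H-1)mN$. The construction takes polynomial time.

**Suppose $\varphi$ is unsatisfiable.** Assign the idempotent $E_p\otimes e\otimes f$ to the vertex $(p,e,f)$, with $E_p$ from Proposition 3(b). Non-adjacent distinct vertices receive orthogonal idempotents. Each rank is the fraction $1/|S|$ of the total dimension. Lemma 2 gives $\Theta(G)\le|S|$, so $\Theta(G)=|S|$.

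**Suppose $\varphi$ is satisfiable.** Take $p_0,\dots,p_{H-1}$ from Proposition 3(a). By (6), the map $u\mapsto(p_{\lambda(u)},e_u)$ from $\Lambda$ to $B$ preserves $\perp$. Hence
$$\Theta(G)\ \ge\ \Theta(\Lambda\boxtimes U)\ \ge\ \Big(H-\frac{r+2}{H}\Big)mN\ \ge\ |S|+\frac{mN}{2}\ \ge\ |S|+1.\qquad∎$$

## References

1. N. Alon and E. Lubetzky, The Shannon capacity of a graph and the independence numbers of its powers, *IEEE Trans. Inform. Theory* 52 (2006); arXiv:cs/0608021.
2. D. A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in NC¹, *J. Comput. System Sci.* 38 (1989).
3. Z. Bar-Yossef, Y. Birk, T. S. Jayram and T. Kol, Index coding with side information, *IEEE Trans. Inform. Theory* 57 (2011).
4. S. Beigi and P. W. Shor, On the complexity of computing zero-error and Holevo capacity of quantum channels, arXiv:0709.2090.
5. A. Bhattacharyya, A. Mehta and Y. Zhao, On the undecidability of quantum channel capacities, arXiv:2601.22471.
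6. D. Bini, Relations between exact and approximate bilinear algorithms. Applications, *Calcolo* 17 (1980).
7. A. Blasiak, *A Graph-Theoretic Approach to Network Coding*, PhD thesis, Cornell University, 2013.
8. H. Boche and C. Deppe, Computability of the zero-error capacity of noisy channels, *Proc. IEEE Information Theory Workshop*, 2021.
9. B. Bukh and C. Cox, On a fractional version of Haemers' bound, *IEEE Trans. Inform. Theory* 65 (2019); arXiv:1802.00476.
10. L. Kühne and G. Yashfe, Representability of matroids by $c$-arrangements is undecidable, *Israel J. Math.* 252 (2022).
11. D. de Boer, P. Buys and J. Zuiddam, The asymptotic spectrum distance, graph limits, and the Shannon capacity, arXiv:2404.16763.
12. P. Buys, S. Polak and J. Zuiddam, Lean-verified lower bounds for the Shannon capacity of odd cycles, arXiv:2607.29681.
13. W. Haemers, On some problems of Lovász concerning the Shannon capacity of a graph, *IEEE Trans. Inform. Theory* 25 (1979).
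14. L. Lovász, On the Shannon capacity of a graph, *IEEE Trans. Inform. Theory* 25 (1979).
15. S. C. Polak, *New Methods in Coding Theory: Error-Correcting Codes and the Shannon Capacity*, PhD thesis, University of Amsterdam, 2019; arXiv:2005.02945.
16. C. E. Shannon, The zero error capacity of a noisy channel, *IRE Trans. Inform. Theory* 2 (1956).
17. J. Zuiddam, The asymptotic spectrum of graphs and the Shannon capacity, *Combinatorica* 39 (2019).
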